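\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\newtheorem{Definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Reducibility and the focusing NLS]{Holomorphic reducibility of quasi-periodic Zakharov--Shabat systems and generic unboundedness for the focusing NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

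\begin{abstract}
We study the focusing cubic nonlinear Schr\"odinger equation on the line with quasi-periodic initial data. For every Diophantine frequency vector with at least two components, we show that a generic datum produces an unbounded solution, whose amplitude outgrows any prescribed sublinear function along a sequence of times. This holds in the finitely differentiable, smooth and analytic topologies, for small and large data alike. Hence the almost periodicity in time predicted by Deift, which is known for small analytic data in the defocusing case, fails generically in the focusing case. The proof rests on a reducibility theorem: after a small analytic perturbation, the Lax system is reducible on a whole complex disc of spectral parameters, with exactly one open gap in that disc.
\end{abstract}

\maketitle

\section{Introduction}

Consider the focusing cubic nonlinear Schr\"odinger equation (NLS) with a quasi-periodic initial value:
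\begin{equation}\label{nls}
iu_t+u_{xx}+2|u|^2u=0,\qquad u(0,x)=U_0(x\omega),\quad x\in\R.
\end{equation}
Here $U_0$ is a complex function on $\T^d=\R^d/2\pi\Z^d$, and the frequency $\omega\in\R^d$ is rationally independent. Write $\partial=\omega\cdot\nabla_\theta$. By the solution of \eqref{nls} we mean $u(t,x)=U(t,x\omega)$, where
\begin{equation}\label{NLS}
iU_t+\partial^2U+2|U|^2U=0,\qquad U(0,\cdot)=U_0 .
\end{equation}

If $d=1$, conservation of mass and energy keeps every $H^1$ solution bounded for all time. If $d\geq2$, the conserved quantities only involve derivatives in the direction $\omega$, and this argument breaks down. Our aim is to show that boundedness itself breaks down, for generic data of every size.

\subsection{Unbounded solutions}
Deift \cite{De08,De17} conjectured that solutions of the KdV equation with almost periodic data are almost periodic in time. The same question has been raised for NLS \cite{DLX}, and the growth of the amplitude for non-decaying data is discussed by Dodson, Soffer and Spencer \cite{DSS}. The basic test case is that of small analytic quasi-periodic data with a Diophantine frequency. For KdV, Damanik and Goldstein \cite{DG} constructed global solutions in this case, and Binder, Damanik, Goldstein and Luki\'c \cite{BDGL} proved their almost periodicity. Fillman, Li, Luki\'c and Zhou \cite{FLLZ} obtained the same conclusion for the defocusing NLS; see also \cite{Zh}. These works use the self-adjointness of the Lax operator. For the focusing equation, to our knowledge, it was not known whether such solutions stay bounded.

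We need some notation. Let $|k|=\sum|k_i|$ for $k\in\Z^d$. We call $\omega$ \emph{Diophantine} if there are $\kappa,\tau>0$ with
\begin{equation}\label{dc}
|k\cdot\omega|\geq\kappa|k|^{-\tau},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
For $h\geq0$, let $\A_h$ be the Banach algebra of functions $U=\sum U_ke^{ik\cdot\theta}$ with
$$
|U|_h=\sum_k|U_k|e^{h|k|}<\infty .
$$
For $h>0$ its elements are analytic. Each $U_0\in\A_0$ generates a unique solution in $\A_0$ on a maximal interval $[0,T^*)$, where $T^*=T^*(U_0)\leq\infty$.

\begin{Theorem}\label{main}
Let $d\geq2$ and let $\omega$ be Diophantine. Let $\mathcal X$ be one of the spaces
$$
C^k(\T^d)\ \ (k\in\N,\ k>d/2),\qquad H^s(\T^d)\ \ (s>d/2),\qquad C^\infty(\T^d),\qquad \A_h\ \ (h\geq0).
$$
Let $\varphi:[0,\infty)\to[1,\infty)$ be nondecreasing, with $\varphi(t)/t\to0$ as $t\to\infty$. Then, for all $U_0$ in a dense $G_\delta$ subset of $\mathcal X$, the solution of \eqref{nls} satisfies
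\begin{equation}\label{growth}
\sup_{0\leq t<T^*}\frac{\|u(t,\cdot)\|_{L^\infty(\R)}}{\varphi(t)}=\infty .
\end{equation}
In particular, a generic solution is unbounded. It is therefore not almost periodic in time with values in $L^\infty(\R)$.
\end{Theorem}

\begin{Remark}
There is no condition on the size of $U_0$. Thus unbounded solutions start arbitrarily close to any given datum, including $0$. For a global solution, \eqref{growth} says that $\limsup_{t\to\infty}\|u(t)\|_{L^\infty}/\varphi(t)=\infty$. Our argument neither uses nor proves that $T^*=\infty$, and it does not decide the fate of an individual datum such as $\cos x+\cos\sqrt2x$.
\end{Remark}

Let us recall the related results. Local well-posedness for almost periodic data is due to Oh \cite{Oh}. Global flows for non-decaying data are the subject of the recent papers of Kotani, Wang, Xu and Zhang \cite{KWXZ} and, in the defocusing case, of Klaus \cite{Kl}. On the negative side of Deift's conjecture, Chapouto, Killip and Vi\c{s}an \cite{CKV} found a bounded KdV solution which loses spatial almost periodicity by developing discontinuities. Smooth limit-periodic data whose KdV and defocusing NLS evolutions are not almost periodic in time are constructed in \cite{LP}; see also the program \cite{DLVY}. In contrast with these constructions, Theorem \ref{main} includes small analytic data with a fixed Diophantine frequency, which is the setting of the positive results.

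\subsection{Instability}
The mechanism behind Theorem \ref{main} is modulational instability. For a plane wave it is described by the Akhmediev breathers \cite{AK}. These solutions are not almost periodic in time, but they are bounded and very special. For a fixed spatial period the instability is absent at small amplitude, where Birkhoff coordinates exist \cite{KLTZ}. The long-time effect of the instability on non-decaying fields is studied in physics under the name of integrable turbulence \cite{Za}.

The next theorem says that, when $d\geq 2$, a strong form of the instability is present on a dense set of data.

\begin{Theorem}\label{inst}
Let $d\geq2$, let $\omega$ be Diophantine and let $h>0$. There is a dense set of $V\in\A_h$ with the following property. If $T^*(V)=\infty$, then there are $c>0$, times $T_n\to\infty$ and data $V_n\in\A_h$ with global solutions $u_n$ such that
$$
|V_n-V|_h\leq e^{-cT_n},\qquad \|u_n(T_n,\cdot)\|_{L^\infty(\R)}\geq cT_n .
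$$
\end{Theorem}

The data $V_n$ are obtained by Darboux transformations. The use of such transformations at non-real double points is classical in the periodic problem; see Li and McLaughlin \cite{LM}. It is also well known that $N$ aligned solitons or breathers, with spectral parameters $\lambda_j$, add $2\sum\Im\lambda_j$ to the amplitude. See \cite{AM,BLM}, and \cite{BT} for the finite-gap analogue. Those works start from a periodic or an explicit solution. Here the background is close to an arbitrary quasi-periodic function, and we have no description of its evolution.

\subsection{Reducibility}
Let $\sigma_2=\left(\begin{smallmatrix}0&-i\\ i&0\end{smallmatrix}\right)$ and $\sigma_3=\left(\begin{smallmatrix}1&0\\0&-1\end{smallmatrix}\right)$. Equation \eqref{NLS} is associated with the Zakharov--Shabat system $\partial y=L_Uy$, where
$$
L_U(\lambda,\theta)=-i\lambda\sigma_3+Q_U(\theta),\qquad Q_U=\begin{pmatrix}0&U\\-\overline U&0\end{pmatrix},\qquad\lambda\in\C .
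$$
A change of variables $y=Z\tilde y$ replaces a coefficient matrix $L$ by
$$
L^Z=Z^{-1}(LZ-\partial Z).
$$

\begin{Definition}
We say that $L_U$ is holomorphically reducible on a disc $D\subset\C$ if there is $Z:D\times\T^d\to SL(2,\C)$, holomorphic in $\lambda$ and smooth in $\theta$, such that $L_U^Z=A(\lambda)$ does not depend on $\theta$.
\end{Definition}

\begin{Theorem}\label{red}
Let $\omega$ be Diophantine and let $h>0$. For a dense set of $V\in\A_h$, the system $L_V$ is holomorphically reducible on a disc centered on the real axis, and the zeros of $\det A$ in this disc are two simple, non-real, conjugate points.
\end{Theorem}

KAM reducibility goes back to Dinaburg and Sinai \cite{DS}, Moser and P\"oschel \cite{MP} and Eliasson \cite{El}. Our starting point is the way Cai and Ge \cite{CG} prove generic Cantor spectrum for $C^k$ potentials. They establish quantitative reducibility, including at rational rotation numbers. They then compute in the reducing frame how a perturbation opens a collapsed gap, following \cite{MP}, and conclude by Baire's theorem.

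We carry this scheme over to the non-self-adjoint operator behind \eqref{nls}. Opening a gap now creates an arc of spectrum that crosses the real axis. We open one gap and keep all the others in the disc collapsed. Since $d\geq2$, the points with rational rotation number are dense on the arc, and each of them carries a breather with frequency vector $\omega$.

To keep the gaps collapsed we add a counterterm to the potential, in the spirit of Moser \cite{Mo}. (For Schr\"odinger operators, closing all the gaps in an interval by an analytic perturbation has been attributed to unpublished work of Avila and Jitomirskaya.) Our counterterm is the residue of the solution of the homological equation, and no spectral parameter has to be excluded.

\subsection{Structure of this paper}
Section 2 collects the standard facts that we need. Section 3 contains the KAM scheme and a quantitative form of Theorem \ref{red}. In Section 4 we show that a Floquet solution on the arc becomes exponentially small in time, and we deduce Theorems \ref{inst} and \ref{main}. The Appendix proves the lemma on Darboux transformations.

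\section{Preliminaries}

\subsection{The Cauchy problem}\label{cauchy}
The group $e^{it\partial^2}$ is isometric on the algebras $\A_0$ and $H^s(\T^d)$, $s>d/2$. By the contraction principle, \eqref{NLS} is locally well-posed in each of them. In particular, if $t<T^*(U_0)$, then the time-$t$ map is defined and continuous on an $\A_0$-neighborhood of $U_0$.

We have $H^s\subset\A_0\subset L^\infty$, and $\||U|^2U\|_{H^s}\leq C\|U\|_{L^\infty}^2\|U\|_{H^s}$. So Gronwall's inequality gives two facts for smooth $U_0$. The solution is smooth on $[0,T^*)\times\T^d$, and it is unbounded if $T^*<\infty$. Smooth solutions conserve the $L^2(\T^d)$ norm. Finally, $\|u(t)\|_{L^\infty(\R)}=\|U(t)\|_{L^\infty(\T^d)}$, since $\R\omega$ is dense in $\T^d$.

\subsection{The Lax pair}
Put
$$
M_U=2\lambda L_U+i\sigma_3(\partial Q_U-Q_U^2).
$$
For smooth $U$, equation \eqref{NLS} is equivalent to
\begin{equation}\label{zc}
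\partial_tL_U-\partial M_U+[L_U,M_U]=0 .
\end{equation}
If $\lambda=\xi+i\eta$, the Hermitian parts of $L_U$ and $M_U$ are
\begin{equation}\label{herm}
\tfrac12(L_U+L_U^*)=\eta\sigma_3,\qquad \tfrac12(M_U+M_U^*)=4\xi\eta\sigma_3+2i\eta Q_U .
\end{equation}

We call a matrix function $F(\lambda,\theta)$ \emph{symmetric} if
$$
F(\bar\lambda,\theta)=\sigma_2\overline{F(\lambda,\theta)}\sigma_2 .
$$
This property is preserved by sums, products, inverses and exponentials. For a scalar it means $f(\bar\lambda)=\overline{f(\lambda)}$. For $Z$ with values in $SL(2,\C)$ it means $Z(\bar\lambda,\theta)^*=Z(\lambda,\theta)^{-1}$. The matrices $i\sigma_3$, $L_U$ and $M_U$ are symmetric. A symmetric off-diagonal matrix that does not depend on $\lambda$ has the form $Q_W$.

\begin{Lemma}\label{persist}
Let $U$ be a smooth solution of \eqref{NLS}. Suppose that $L_{U(0)}$ is holomorphically reduced to $A(\lambda)$ by a symmetric $Z$. Define $Z(t)$ by $\partial_tZ(t)=M_{U(t)}Z(t)$ and $Z(0)=Z$. Then $Z(t)$ is symmetric, and it holomorphically reduces $L_{U(t)}$ to the same $A(\lambda)$.
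\end{Lemma}

\begin{proof}
The matrix $M_U$ is symmetric, traceless and polynomial in $\lambda$. So $Z(t)$ is symmetric, has determinant one and is holomorphic in $\lambda$. By \eqref{zc}, the matrix $E=\partial Z(t)-L_{U(t)}Z(t)+Z(t)A$ solves $\partial_tE=M_UE$. It vanishes at $t=0$, hence for all $t$.
\end{proof}

We will also use the identity
\begin{equation}\label{expo}
L^{e^X}=L-\int_0^1e^{-sX}\big(\partial X-[L,X]\big)e^{sX}\,ds ,
\end{equation}
which follows by differentiating $L^{e^{sX}}$ in $s$.

\subsection{Darboux transformations}
The following statement is classical \cite{MS}. A proof in our normalization is given in the Appendix.

\begin{Lemma}\label{darboux}
Let $U$ be a smooth solution of \eqref{NLS} on $[0,\infty)\times\T^d$. Let $\lambda_1,\dots,\lambda_N$ be distinct points of the upper half-plane, and put $q(\lambda)=\prod_j(\lambda-\lambda_j)(\lambda-\bar\lambda_j)$. Let $y_j:[0,\infty)\times\T^d\to\C^2\setminus\{0\}$ be smooth solutions of
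\begin{equation}\label{lin}
\partial y_j=L_U(\lambda_j)y_j,\qquad\partial_ty_j=M_U(\lambda_j)y_j .
\end{equation}
Then there are a smooth solution $\tilde U$ of \eqref{NLS} on $[0,\infty)\times\T^d$ and a symmetric matrix polynomial $\cT=\lambda^NI+\lambda^{N-1}\cT^{(1)}+\cdots$, with smooth coefficients, such that:
\begin{enumerate}
\item[(a)] $\partial\cT=L_{\tilde U}\cT-\cT L_U$, $\ \partial_t\cT=M_{\tilde U}\cT-\cT M_U$, and $Q_{\tilde U}-Q_U=i[\sigma_3,\cT^{(1)}]$;
\item[(b)] $\cT(\lambda_j)y_j=0$, $\ \det\cT=q$, and $\|\cT(\lambda)\|\leq\prod_j|\lambda-\bar\lambda_j|$ for $\Im\lambda\geq0$;
\item[(c)] if at some point $(t,\theta)$ all the $y_j$ are multiples of one vector $(1,z)^{\mathsf T}$ with $|z|=1$, then $\tilde U=U+2\bar z\sum_j\Im\lambda_j$ at that point.
\end{enumerate}
\end{Lemma}

\section{Reducibility on a disc}

Fix $\Lambda\geq10$ and $\lambda_*\in\{0,\Lambda\}$, and let $D_r=\{|\lambda-\Lambda|<r\}$. For $F=\sum F_k(\lambda)e^{ik\cdot\theta}$ with holomorphic matrix coefficients, put
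$$
|F|_{r,h}=\sum_k\sup_{D_r}\|F_k\|\,e^{h|k|},\qquad\la F\ra=F_0 .
$$
This norm is submultiplicative, and $|Z^{-1}|_{r,h}=|Z|_{r,h}$ if $\det Z=1$. In this section the conjugations take values in $SL(2,\C)$, the matrices $A,F,X$ are traceless, and all of them are symmetric. We denote by $c_0$ a small absolute constant. In Lemma \ref{step} and Proposition \ref{kam}, the positive constants $c,C$ depend only on $\kappa$ and $\tau$.

We begin with one step of the iteration.

\begin{Lemma}\label{step}
Let $0<\gamma\leq\frac14$, $2+2\gamma\leq r\leq9$, $h>\gamma$ and $K\geq1$. Suppose that $U\in\A_h$ and $L_U^Z=A(\lambda)+F$ on $D_r$, where
$$
|Z|_{r,h}\leq K,\qquad|F|_{r,h}\leq\epsilon\leq cK^{-2}\gamma^{\tau+2}.
$$
Suppose also that $a=A+i(\lambda-\lambda_*)\sigma_3$ satisfies $\|a\|+\|\partial_\lambda a\|\leq2c_0$ on $D_r$. Then there are $W,X,F_+$ such that
$$
L_{U+W}^{\,e^XZ}=A+\la F\ra+F_+\quad\text{on }D_{r-2\gamma},
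$$
with the estimates
$$
|W|_{h-\gamma}+|X|_{r-2\gamma,h-\gamma}\leq CK^2\gamma^{-\tau-2}\epsilon,\qquad|F_+|_{r-2\gamma,h-\gamma}\leq CK^6\gamma^{-2\tau-4}\epsilon^2 .
$$
\end{Lemma}

\begin{proof}
\textbf{Choice of contours.} On $D_r\setminus D_1$ we have $|\lambda-\lambda_*|\geq1$. There $A$ is diagonalized by a matrix close to the identity. Its eigenvalues are $\mp i\rho(\lambda)$, where
$$
\rho=\lambda-\lambda_*+O(c_0),\qquad\rho'=1+O(c_0).
$$
Fix $k\neq0$ and consider the two sets
$$
\{\lambda\in D_r\setminus D_2:\ |\rho(\lambda)\mp k\cdot\omega/2|\leq\gamma/10\}.
$$
Two points of the same set are at distance at most $\gamma/5+O(c_0)<1$. So the segment between them lies in $D_r\setminus D_1$. The bound $|\rho'-1|\leq\frac12$ then shows that their distance is at most $2\gamma/5$.

Hence there is a circle $\Gamma_k$, with center $\Lambda$ and radius in $[r-\gamma,r)$, that avoids both sets. We take $\Gamma_{-k}=\Gamma_k$. The eigenvalues of $\operatorname{ad}A$ are $0$ and $\pm2i\rho$. By \eqref{dc}, the equation
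$$
i(k\cdot\omega)Y_k-[A,Y_k]=F_k
$$
has a unique traceless solution on $\Gamma_k$, and $\|Y_k\|\leq C\gamma^{-1}|k|^\tau\sup_{D_r}\|F_k\|$ there.

\textbf{The counterterm.} For $z\in\Gamma_k$ put $X_k(z,\theta)=ZY_ke^{ik\cdot\theta}Z^{-1}$. Since $\partial Z=L_UZ-Z(A+F)$, we have on $\Gamma_k$
\begin{equation}\label{homo}
\partial X_k-[L_U(z),X_k]=Z\big(F_k-[F,Y_k]\big)e^{ik\cdot\theta}Z^{-1}.
\end{equation}
For $\lambda\in D_{r-2\gamma}$ define
$$
X=\sum_{k\neq0}\frac1{2\pi i}\oint_{\Gamma_k}\frac{X_k\,dz}{z-\lambda},\qquad R=\sum_{k\neq0}\frac1{2\pi i}\oint_{\Gamma_k}X_k\,dz,
$$
$$
E=\sum_{k\neq0}\frac1{2\pi i}\oint_{\Gamma_k}\frac{Z[F,Y_k]e^{ik\cdot\theta}Z^{-1}}{z-\lambda}\,dz .
$$
Here $|z-\lambda|\geq\gamma$, and $|k|^\tau e^{-\gamma|k|}\leq C\gamma^{-\tau}$. So in the norm $|\cdot|=|\cdot|_{r-2\gamma,h-\gamma}$ we get
$$
|X|+|R|\leq CK^2\gamma^{-\tau-2}\epsilon,\qquad|E|\leq CK^2\gamma^{-\tau-2}\epsilon^2 .
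$$
By uniqueness, $X_{-k}(\bar z,\theta)=\sigma_2\overline{X_k(z,\theta)}\sigma_2$. Therefore $X$ and $R$ are symmetric. The matrix $-i[\sigma_3,R]$ is symmetric, off-diagonal and independent of $\lambda$, so it equals $Q_W$ for some $W$.

Now take the Cauchy integral of \eqref{homo} over $\Gamma_k$ and sum over $k$. We use that $L_U(z)=L_U(\lambda)-i(z-\lambda)\sigma_3$ and that $ZF_kZ^{-1}$ is holomorphic in $D_r$. The result is
$$
\partial X-[L_U,X]=Z(F-\la F\ra)Z^{-1}+Q_W-E .
$$

\textbf{The new error.} Put
$$
S=\partial X-[L_{U+W},X]=Z(F-\la F\ra)Z^{-1}+Q_W-E-[Q_W,X].
$$
Then $|S|\leq CK^2\gamma^{-\tau-2}\epsilon$. By \eqref{expo}, the required conjugation holds with
$$
F_+=Z^{-1}\Big(E+[Q_W,X]+S-\int_0^1e^{-sX}Se^{sX}\,ds\Big)Z .
$$
Since $|X|\leq1$, we have $|F_+|\leq CK^2\big(|E|+|Q_W||X|+|S||X|\big)$. This gives the stated bound.
\end{proof}

\begin{Proposition}\label{kam}
Let $2\leq r\leq8$, $h>0$ and $K\geq1$. Suppose that $U\in\A_{h+1}$ and $L_U^Z=A(\lambda)+F$ on $D_{r+1}$, where
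$$
|Z|_{r+1,h+1}\leq K,\qquad|F|_{r+1,h+1}\leq\epsilon\leq cK^{-6}.
$$
Suppose also that $a=A+i(\lambda-\lambda_*)\sigma_3$ satisfies $\|a\|+\|\partial_\lambda a\|\leq c_0$ on $D_{r+1}$. Then there are $\hat U,\hat Z,\hat A$ with $L_{\hat U}^{\hat Z}=\hat A(\lambda)$ on $D_r$ and
$$
|\hat U-U|_h\leq CK^2\epsilon,\qquad|\hat Z-Z|_{r,h}\leq CK^3\epsilon,\qquad\sup_{D_r}\|\hat A-A-\la F\ra\|\leq CK^6\epsilon^2 .
$$
\end{Proposition}

\begin{proof}
Apply Lemma \ref{step} repeatedly, with $\gamma_j=2^{-j-2}$ for $j\geq0$ and with $2K$ in place of $K$. The total loss is $1$ in the radius and $\frac12$ in the width.

Let $\epsilon_j$ be the norm of the $j$-th error, and put $b=2^{2\tau+5}$. We claim that $\epsilon_j\leq b^{-j}\epsilon$. Assume this up to index $j$. Then $\sum_{i\leq j}\gamma_i^{-\tau-2}\epsilon_i\leq C\epsilon$. So the conjugation has changed by at most $CK^3\epsilon\leq K$. By Cauchy's estimate, $\|a\|+\|\partial_\lambda a\|$ has increased by at most $C\epsilon\leq c_0$. Thus the lemma applies again, and for small $c$ it gives
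$$
\epsilon_{j+1}\leq CK^62^{(2\tau+4)j}b^{-2j}\epsilon^2\leq CK^6b^{-j}\epsilon^2\leq b^{-j-1}\epsilon .
$$
This proves the claim, and also $\sum_{j\geq1}\epsilon_j\leq CK^6\epsilon^2$. The potentials, conjugations and constant parts therefore converge, and their limits satisfy the stated bounds.
\end{proof}

We can now prove the quantitative form of Theorem \ref{red}. From here to the end of Section \ref{decay}, the constants in $O(\cdot)$ depend only on $\omega$, $U_0$ and $h$.

\begin{Theorem}\label{quant}
Let $U_0$ be a trigonometric polynomial and let $h>0$. Let $\Lambda\in|\omega_1|\N$ be sufficiently large, and put
$$
\delta=\exp(-\Lambda^{3/2}).
$$
Then there are $V\in\A_h$ with $|V-U_0|_h=O(\Lambda^{-1})$, a symmetric $Z$ with $|Z|_{4,h}<\infty$, and symmetric holomorphic scalar functions $\alpha,p$ on $D_4$, such that
\begin{equation}\label{normal}
L_V^Z=A=\begin{pmatrix}-i\alpha&2\delta p\\-2\delta p&i\alpha\end{pmatrix}.
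\end{equation}
Moreover,
\begin{equation}\label{alpha}
\alpha=\lambda-\Lambda+O(\Lambda^{-1}),\quad p=1+O(\Lambda^{-1})\ \text{ on }D_4,\qquad\alpha'=1+O(\Lambda^{-2})\ \text{ on }D_3 .
\end{equation}
\end{Theorem}

\begin{proof}
\textbf{First step: closing all gaps.} Write $Q=Q_{U_0}$. For $\lambda\in D_{\Lambda/2}$, let $Y$ be the off-diagonal trigonometric polynomial with the same Fourier support as $Q$ that solves
$$
\partial Y+i\lambda[\sigma_3,Y]=Q .
$$
The divisors $k\cdot\omega\pm2\lambda$ involve finitely many $k$ and have modulus at least $\Lambda/2$. So $Y$ is symmetric and $|Y|_{\Lambda/2,h+2}=O(\Lambda^{-1})$. By \eqref{expo},
$$
L_{U_0}^{e^Y}=-i\lambda\sigma_3+F,\qquad F=Q-\int_0^1e^{-sY}(Q-[Q,Y])e^{sY}\,ds .
$$
Thus $|F|_{\Lambda/2,h+2}=O(\Lambda^{-1})$. By Cauchy's estimate, $\partial_\lambda\la F\ra=O(\Lambda^{-2})$ on $D_7$.

Apply Proposition \ref{kam} with $\lambda_*=0$, $r=6$, $K=2$, and with $h+1$ in place of $h$. We obtain $U_1$ and $Z_1$ with
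$$
|U_1-U_0|_{h+1}+|Z_1-I|_{6,h+1}=O(\Lambda^{-1}),\qquad L_{U_1}^{Z_1}=A_1=-i\lambda\sigma_3+\la F\ra+O(\Lambda^{-2}).
$$
The off-diagonal entries of $A_1$ are $O(\Lambda^{-1})$. So $\det A_1$ has a symmetric square root $\rho=i(A_1)_{11}+O(\Lambda^{-3})$, and
$$
\rho=\lambda+O(\Lambda^{-1}),\qquad\rho'=1+O(\Lambda^{-2})\qquad\text{on }D_5 .
$$
The matrix $\frac12(I+i\rho^{-1}A_1\sigma_3)$ is symmetric, equals $I+O(\Lambda^{-2})$, and conjugates $A_1$ to $-i\rho\sigma_3$. We divide it by the square root of its determinant and absorb it into $Z_1$. So we may assume that $A_1=-i\rho\sigma_3$.

\textbf{Second step: opening one gap.} Choose $m=(m_1,0,\dots,0)\in\Z^d$ with $m\cdot\omega=\Lambda$, and put
$$
Z_2=Z_1e^{-i(m\cdot\theta)\sigma_3},\qquad W=2\delta e^{-2im\cdot\theta}.
$$
Then
$$
L_{U_1+W}^{Z_2}=-i(\rho-\Lambda)\sigma_3+\tilde F,\qquad\tilde F=Z_2^{-1}Q_WZ_2 .
$$
Since $|m|=O(\Lambda)$, we have $|Z_2|_{5,h+1}\leq e^{O(\Lambda)}$ and $|W|_{h+1}+|\tilde F|_{5,h+1}\leq\delta e^{O(\Lambda)}$. For real $\theta$, the matrix $e^{-i(m\cdot\theta)\sigma_3}$ is unitary and $Z_1=I+O(\Lambda^{-1})$. Hence the Moser--P\"oschel average is
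$$
\la\tilde F\ra=2\delta\begin{pmatrix}0&1\\-1&0\end{pmatrix}+O(\delta\Lambda^{-1}).
$$

By the choice of $\delta$, Proposition \ref{kam} applies with $\lambda_*=\Lambda$ and $r=4$. It gives $V$ with $|V-U_1|_h\leq\delta e^{O(\Lambda)}$, and it reduces $L_V$ on $D_4$ to
$$
-i(\rho-\Lambda)\sigma_3+\la\tilde F\ra+O(\delta^2e^{O(\Lambda)})=\begin{pmatrix}-i\alpha&2\delta\beta\\-2\delta\tilde\beta&i\alpha\end{pmatrix}.
$$
Here $\alpha=\rho-\Lambda+O(\delta)$ is symmetric, $\beta=1+O(\Lambda^{-1})$, and $\tilde\beta(\lambda)=\overline{\beta(\bar\lambda)}$. Finally, conjugate by the symmetric matrix $\operatorname{diag}(g,g^{-1})$ with $g=(\beta/\tilde\beta)^{1/4}$. This gives \eqref{normal} with $p=(\beta\tilde\beta)^{1/2}$. The bound on $\alpha'$ follows from the bound on $\rho'$ and Cauchy's estimate.
\end{proof}

Put $\zeta=\alpha/p$. Then $\zeta=\lambda-\Lambda+O(\Lambda^{-1})$ on $D_4$, so $\zeta$ is univalent on $D_3$. Also $\det A=p^2(\zeta^2+4\delta^2)$. Since trigonometric polynomials are dense in $\A_h$, Theorem \ref{red} follows.

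\section{Dynamical applications}

In Sections \ref{decay} and \ref{superpose}, $V$ is given by Theorem \ref{quant}, and we assume that the solution $U(t)$ with $U(0)=V$ is global. Let $Z(t,\lambda,\theta)$ be as in Lemma \ref{persist}. Integrals over $\T^d$ are taken with respect to the normalized measure.

\subsection{Decay of a Floquet solution}\label{decay}
The function $\zeta$ has a symmetric inverse $\lambda(\zeta)\in D_3$ on $|\zeta|<2$. It satisfies $\lambda(\zeta)=\Lambda+\zeta+O(\Lambda^{-1})$ and $\lambda'(\zeta)=1+O(\Lambda^{-1})$. We uniformize the eigenvalues of $A$ by a variable $w$ with $\frac23\delta^2\leq|w|\leq\frac32$. Put
$$
w^\star=-\frac{\delta^2}w,\qquad\zeta=w+w^\star,\qquad\mu=w-w^\star,\qquad\nu=p\mu,\qquad v(w)=\begin{pmatrix}1\\-i\delta/w\end{pmatrix}.
$$
We regard $\lambda$, $p$ and $\nu$ as symmetric holomorphic functions of $w$. They satisfy $\lambda(w^\star)=\lambda(w)$, $\nu(w^\star)=-\nu(w)$ and $Av=-i\nu v$. The vector
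$$
\psi(t,w,\theta)=Z(t,\lambda(w),\theta)\,v(w)
$$
is holomorphic in $w$ and never vanishes. It solves
\begin{equation}\label{psi}
\partial\psi=(L_U+i\nu)\psi,\qquad\partial_t\psi=M_U\psi .
\end{equation}
Since $Z$ is symmetric and has determinant one, a direct computation with $v$ gives
\begin{equation}\label{ids}
\begin{gathered}
\det\big(\psi(w),\psi(w^\star)\big)=\frac{i\mu}\delta,\qquad\psi(\bar w)^*\psi(w)=1+\frac{\delta^2}{w^2},\\
\psi(w^\star)=\frac w\delta\,\sigma_2\overline{\psi(\bar w)} .
\end{gathered}
\end{equation}

Let $w_0=\delta e^{3\pi i/4}$ and $B=\{|w-w_0|\leq\delta^2\}$. Then $w_0^\star=\delta e^{\pi i/4}$, so $\zeta(w_0)=i\sqrt2\delta$ and $\mu(w_0)=-\sqrt2\delta$. On $B$ we have
\begin{equation}\label{coord}
\frac{d\nu}{dw}=1-i+O(\Lambda^{-1}),\qquad\frac{d\lambda}{dw}=1+i+O(\Lambda^{-1}),\qquad\delta\leq\Im\lambda\leq2\delta .
\end{equation}
So $\nu$ and $\lambda$ are bi-Lipschitz coordinates on $B$. The function $p$ is real for real $\lambda$, and $p'=O(\Lambda^{-1})$ on $D_3$. Hence $\Im\nu(w_0)=O(\delta^2\Lambda^{-1})$. It follows that
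\begin{equation}\label{interval}
\nu(B)\ \text{contains a real interval $J$ of length $\delta^2$.}
\end{equation}

\begin{Proposition}\label{small}
If $\Lambda$ is large enough, then for every $T\geq T_0(V)$ there is $\theta_T\in\T^d$ such that
$$
|\psi(T,w,\theta_T)|\leq e^{-\delta^2T}\qquad\text{for all $w\in B$ with $\nu(w)\in\R$.}
$$
\end{Proposition}

The rate $\delta^2$ is far below the errors in our estimates on the background, which are powers of $\Lambda^{-1}$. We therefore estimate $\psi$ for $|w|$ of order one, and transfer the information to $|w|\approx\delta$ by potential theory. The averaging in Step 1 follows Johnson--Moser \cite{JM} and Kotani \cite{Ko}. Step 2 is a Carleman-type growth estimate.

\begin{proof}
Define
$$
H(w,\theta)=\frac1T\log|\psi(T,w,\theta)|-4\Lambda\Im\nu(w).
$$
This function is continuous, and subharmonic in $w$. Let $\Omega=\{\frac12<|w|<\frac32\}$.

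\textbf{Step 1: averages over the torus.} Put $n=\psi^*\sigma_3\psi/|\psi|^2\in[-1,1]$ and write $\lambda=\xi+i\eta$. By \eqref{herm} and \eqref{psi},
\begin{equation}\label{logs}
\partial\log|\psi|=\eta n-\Im\nu,\qquad\partial_t\log|\psi|=4\xi\eta n+2\eta\,\frac{\psi^*iQ_U\psi}{|\psi|^2}.
\end{equation}
Integrating the first identity over $\T^d$ gives $\eta\int n\,d\theta=\Im\nu$ for every $t$.

On $\Omega$ we have $\eta=(1+O(\Lambda^{-1}))\Im w$ and $\nu=\alpha+2\delta^2p/w$. By \eqref{alpha} and the symmetry of $\alpha$ and $p$, this gives $\Im\nu=(1+O(\Lambda^{-2}))\eta$. Therefore
\begin{equation}\label{kotani}
\int_{\T^d}(1-n)\,d\theta=O(\Lambda^{-2})\qquad(w\in\Omega,\ t\geq0),
\end{equation}
where real $w$ are included by continuity.

Next, $|\psi^*Q_U\psi|\leq|U|\sqrt{1-n^2}\,|\psi|^2$ and $\|U(t)\|_{L^2}=\|V\|_{L^2}=O(1)$. By \eqref{kotani} and the Cauchy--Schwarz inequality, the last term in \eqref{logs} is $O(\Lambda^{-1})$ in $L^1(\T^d)$. Along the path $\theta(t)=\theta+4\Lambda(T-t)\omega$, \eqref{logs} gives
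$$
\frac d{dt}\log|\psi(t,w,\theta(t))|-4\Lambda\Im\nu=4(\xi-\Lambda)\eta n+2\eta\,\frac{\psi^*iQ_U\psi}{|\psi|^2}.
$$
On $\Omega$ we have $4(\xi-\Lambda)\eta=\Im(2w^2)+O(\Lambda^{-1})$. Now integrate over $0\leq t\leq T$ and divide by $T$. The function $\log|\psi(0,\cdot,\cdot)|$ is bounded, so its contribution is at most $\Lambda^{-1}$ when $T$ is large. We obtain
\begin{equation}\label{mean}
\int_{\T^d}\big|H(w,\theta)-\Im(2w^2)\big|\,d\theta=O(\Lambda^{-1})\qquad(w\in\Omega).
\end{equation}

Let $\mathcal E_\theta$ be the set of $w\in\Omega$ for which $n(T,w,\theta)<\frac12$ or $n(T,\bar w,\theta)<\frac12$. By \eqref{kotani}, the mean over $\theta$ of its area is $O(\Lambda^{-2})$. By \eqref{mean}, Fubini's theorem and Chebyshev's inequality, there is $\theta=\theta_T$ such that
\begin{equation}\label{good}
\begin{gathered}
\operatorname{area}(\mathcal E_\theta)=O(\Lambda^{-2}),\\
\int_\Omega|H-\Im(2w^2)|\,d\mathrm{area}+\int_0^{2\pi}|H(e^{i\vartheta})-2\sin2\vartheta|\,d\vartheta=O(\Lambda^{-1}).
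\end{gathered}
\end{equation}
We fix this $\theta$ and omit it from the notation.

\textbf{Step 2: $H$ is almost odd.} We claim that
\begin{equation}\label{odd}
H(w)+H(\bar w)=\frac1T\log\big(|\psi(w)||\psi(\bar w)|\big)\leq\delta^3\qquad\text{for }|w|=1 .
\end{equation}
Let $w\in\Omega\setminus\mathcal E$. The first components of the unit vectors along $\psi(w)$ and $\psi(\bar w)$ have modulus at least $\sqrt3/2$. Hence $|\psi(\bar w)^*\psi(w)|\geq\frac12|\psi(w)||\psi(\bar w)|$, and \eqref{ids} gives $|\psi(w)||\psi(\bar w)|\leq3$. So the subharmonic function
$$
f(w)=\max\big\{H(w)+H(\bar w)-T^{-1}\log3,\ 0\big\}
$$
vanishes on $\Omega\setminus\mathcal E$.

Let $f_{\max}(s)$ be the maximum of $f$ on the annulus $\big||w|-1\big|\leq s$. Since $\Im(2w^2)$ is odd under conjugation, \eqref{good} gives $\int_\Omega f=O(\Lambda^{-1})$. By the sub-mean inequality, $f_{\max}(\frac14)\leq1$.

Take an integer $\ell$, put $s_j=j/(4\ell)$, and consider the disjoint sets
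$$
\Omega_j=\big\{s_{j-1}<\big||w|-1\big|<s_j\big\},\qquad1\leq j\leq\ell .
$$
Suppose that $\operatorname{area}(\mathcal E\cap\Omega_j)\leq\frac\pi2(8\ell)^{-2}$. If $\big||w|-1\big|=\frac12(s_{j-1}+s_j)$, then the open disc of radius $(8\ell)^{-1}$ about $w$ lies in $\Omega_j$, and $f$ vanishes on at least half of it. Thus $f(w)\leq\frac12f_{\max}(s_j)$. By the maximum principle,
$$
f_{\max}(s_{j-1})\leq\tfrac12f_{\max}(s_j).
$$
By \eqref{good}, the area condition fails for at most $O(\ell^2\Lambda^{-2})$ indices $j$. This number is at most $\ell/2$ if $\ell=\lfloor c\Lambda^2\rfloor$, with $c=c(\omega,U_0,h)>0$ small. Therefore $f_{\max}(0)\leq2^{-\ell/2}$. Since $\delta=\exp(-\Lambda^{3/2})$, this is less than $\delta^3/2$ for large $\Lambda$. Taking $T$ large proves \eqref{odd}.

\textbf{Step 3: a harmonic majorant.} For $|w|=1$ put $H_o(w)=\frac12(H(w)-H(\bar w))$. Its Fourier series is $\sum_{j\geq1}a_j\sin j\vartheta$, where $w=e^{i\vartheta}$. By \eqref{good},
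$$
a_2=2+O(\Lambda^{-1}),\qquad a_j=O(\Lambda^{-1})\quad\text{uniformly for }j\neq2 .
$$
By \eqref{ids}, $H(w^\star)=H(\bar w)+T^{-1}\log(1/\delta)$ for $|w|=1$. Together with \eqref{odd}, this gives for large $T$
$$
H(w)\leq H_o(w)+\delta^3,\qquad H(w^\star)\leq-H_o(w)+\delta^3\qquad(|w|=1).
$$
The harmonic function on $\delta^2<|w|<1$ with boundary values $H_o(w)$ at $w$ and $-H_o(w)$ at $w^\star$ is
$$
\mathcal H(w)=\sum_{j\geq1}\frac{a_j}{1+(-\delta^2)^j}\,\Im\big(w^j-(w^\star)^j\big).
$$
By the maximum principle, $H\leq\mathcal H+\delta^3$ on this annulus.

On $B$ we have
$$
\Im(w-w^\star)=O(\delta^2),\qquad\Im\big(w^2-(w^\star)^2\big)=-2\delta^2+O(\delta^3),
$$
and the terms with $j\geq3$ add up to $O(\delta^3)$. Hence
$$
H\leq-4\delta^2+O(\delta^2\Lambda^{-1})\leq-\delta^2\quad\text{on }B .
$$
Where $\nu$ is real, $H=T^{-1}\log|\psi|$. This proves the proposition.
\end{proof}

\subsection{Superposition of breathers}\label{superpose}
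We now fix a large $\Lambda$ and prove that $V$ has the property stated in Theorem \ref{inst}. This suffices, because trigonometric polynomials are dense in $\A_h$ and $|V-U_0|_h=O(\Lambda^{-1})$. The positive constants $c,C$ may now depend on $V$, $\delta$ and $h$, but not on $N$ or $T$.

\begin{proof}[Proof of Theorem \ref{inst}]
We use $\lambda$ as the coordinate on a neighborhood of $B$. Write $\psi^+(\lambda)=\psi(w)$ and $\psi^-(\lambda)=\psi(w^\star)$. Then
$$
\partial\psi^\pm=(L_U\pm i\nu)\psi^\pm,\qquad\partial_t\psi^\pm=M_U\psi^\pm,\qquad\det(\psi^+,\psi^-)=i\mu/\delta,
$$
and $|\mu|\geq\delta$ on $B$.

\textbf{Step 1: points with rational rotation number.} This is the only place where $d\geq2$ is used. Let $\ell'/\ell$ be a convergent of $\omega_1/\omega_2$, with $\ell$ large. Every integer multiple of $\omega_2/\ell$ lies within $|\omega_2|/\ell$ of a number $a\omega_1+b\omega_2$ with $a,b\in\Z$ and $0\leq a<\ell$. So every interval of length $3|\omega_2|/\ell$ contains such a number.

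Cut the interval $J$ of \eqref{interval} into pieces of this length, and choose one such number in every second piece. We get $N$ numbers $k_j\cdot\omega\in J$, where $c\ell\leq N\leq C\ell$. Let $\lambda_j$ be the point with $\nu(\lambda_j)=k_j\cdot\omega$. By \eqref{coord},
\begin{equation}\label{sep}
|k_j|\leq CN,\qquad|\lambda_j-\lambda_l|\geq\frac{c|j-l|}N,\qquad\Im\lambda_j\geq\delta,\qquad|\lambda_j-\bar\lambda_l|\leq1 .
\end{equation}
For the polynomial $q$ of Lemma \ref{darboux}, this yields
\begin{equation}\label{qprime}
|q'(\lambda_j)|\geq\delta^N(c/N)^{N-1}(j-1)!\,(N-j)!\geq e^{-CN}.
\end{equation}
Put $e_j=e^{ik_j\cdot\theta}$.

\textbf{Step 2: two Darboux transformations.} The vectors $e_j\psi^-(\lambda_j)$ solve \eqref{lin}. Lemma \ref{darboux} gives a solution $U^\flat$ and a polynomial $\cT_1$ with $\cT_1(\lambda_j)\psi^-(\lambda_j)=0$. Define
$$
\chi_j^+=e_j^{-1}\,(\cT_1\psi^+)(\lambda_j),\qquad\chi_j^-=e_j\,\partial_\lambda(\cT_1\psi^-)(\lambda_j).
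$$
Both vectors solve \eqref{lin} with $U^\flat$ in place of $U$. For $\chi_j^-$, differentiate the equations for $\cT_1\psi^-$ in $\lambda$, and use that $\cT_1\psi^-$ vanishes at $\lambda_j$. Differentiating $\det(\cT_1\psi^+,\cT_1\psi^-)=iq\mu/\delta$ in the same way, we get
\begin{equation}\label{wron}
|\det(\chi_j^+,\chi_j^-)|=|q'(\lambda_j)\mu(\lambda_j)|/\delta\geq e^{-CN}.
\end{equation}

So for any $b_1,\dots,b_N\in\C$ the vectors $\chi_j^++b_j\chi_j^-$ never vanish. Apply Lemma \ref{darboux} to $U^\flat$ and these vectors. We obtain a global smooth solution $\tilde U$ and a polynomial $\cT_2$ with
\begin{equation}\label{kernel}
\cT_2(\lambda_j)(\chi_j^++b_j\chi_j^-)=0 .
\end{equation}

\textbf{Step 3: a large value at time $T$.} In this step all functions are evaluated at the point $(T,\theta_T)$ of Proposition \ref{small}. By that proposition, Lemma \ref{darboux}(b) and \eqref{sep},
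$$
|\chi_j^+|\leq e^{-\delta^2T}.
$$
For $|z|=1$ let $y_z=(1,z)^{\mathsf T}$. For a unit vector $\chi$, the set of $z$ with $|\det(\chi,y_z)|<s$ has length $O(s)$, with an absolute constant. The set of $z$ with $\Re(zU^\flat)\geq0$ has length at least $\pi$. So we can choose $z$ with
$$
\Re(zU^\flat)\geq0,\qquad|\det(\chi_j^-,y_z)|\geq\frac cN|\chi_j^-|\quad(1\leq j\leq N).
$$
Take $b_j=-\det(\chi_j^+,y_z)/\det(\chi_j^-,y_z)$. By \eqref{wron},
\begin{equation}\label{bj}
|b_j|\leq CN\frac{|\chi_j^+|}{|\chi_j^-|}\leq CN\frac{|\chi_j^+|^2}{|\det(\chi_j^+,\chi_j^-)|}\leq e^{CN-2\delta^2T}.
\end{equation}
With this choice every $\chi_j^++b_j\chi_j^-$ is a multiple of $y_z$. By Lemma \ref{darboux}(c),
\begin{equation}\label{peak}
|\tilde U(T,\theta_T)|\geq\Re(zU^\flat)+2\sum_j\Im\lambda_j\geq2\delta N .
\end{equation}

\textbf{Step 4: a small perturbation at time $0$.} In this step $t=0$. The rational function $R=\cT_2\cT_1/q$ is symmetric, equals $I$ at infinity, and has at most simple poles. Thus
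$$
R=I+\sum_j\Big(\frac{R_j}{\lambda-\lambda_j}+\frac{\tilde R_j}{\lambda-\bar\lambda_j}\Big),\qquad R_j=\frac{\cT_2(\lambda_j)\cT_1(\lambda_j)}{q'(\lambda_j)},\qquad\tilde R_j=\sigma_2\overline{R_j}\sigma_2 .
$$
By Lemma \ref{darboux}(a),
\begin{equation}\label{diff}
Q_{\tilde U(0)}-Q_V=i\Big[\sigma_3,\sum_j(R_j+\tilde R_j)\Big].
\end{equation}

We have
\begin{equation}\label{res1}
R_j\psi^-(\lambda_j)=0 .
\end{equation}
So $R\psi^-$ is holomorphic at $\lambda_j$, and its value there is $e_j^{-1}\cT_2(\lambda_j)\chi_j^-/q'(\lambda_j)$. Hence \eqref{kernel} says that $R_j\psi^+(\lambda_j)=-b_je_j^2\,(R\psi^-)(\lambda_j)$. Written out, this is
\begin{multline}\label{res2}
R_j\psi^+(\lambda_j)=-b_je_j^2\Big\{R_j\,\partial_\lambda\psi^-(\lambda_j)\\+\Big(I+\sum_{l\neq j}\frac{R_l}{\lambda_j-\lambda_l}+\sum_l\frac{\tilde R_l}{\lambda_j-\bar\lambda_l}\Big)\psi^-(\lambda_j)\Big\}.
\end{multline}

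Since $|Z|_{4,h}<\infty$, the matrix $(\psi^+,\psi^-)(\lambda_j)$, its inverse and the vector $\partial_\lambda\psi^-(\lambda_j)$ are bounded in $\A_h$, uniformly in $j$ and $N$. Complex conjugation is an isometry of $\A_h$. So \eqref{res1} and \eqref{res2} form a system
$$
\mathbf R=\mathbf r+\mathcal K\mathbf R,\qquad\mathbf R=(R_1,\dots,R_N),
$$
where $\mathcal K$ is real-linear. By \eqref{sep} and \eqref{bj},
$$
\|\mathbf r\|+\|\mathcal K\|\leq CN^2\max_j|b_j|e^{2h|k_j|}\leq e^{CN-2\delta^2T}.
$$
This bound holds in both norms $\max_j|R_j|_h$ and $\max_j\|R_j\|_{C^0}$.

Choose $T=C_1N$, with $C_1$ so large that the right side is at most $e^{-2N}$. Then the system has a unique continuous solution. This solution lies in $\A_h$ and satisfies $|R_j|_h\leq2e^{-2N}$. By \eqref{diff}, for large $N$,
$$
|\tilde U(0)-V|_h\leq CNe^{-2N}\leq e^{-N}=e^{-T/C_1}.
$$
By \eqref{peak}, $\|\tilde U(T)\|_{L^\infty}\geq2\delta T/C_1$. Letting $\ell\to\infty$ along the convergents completes the proof.
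\end{proof}

\subsection{Generic unboundedness}

\begin{proof}[Proof of Theorem \ref{main}]
For $j\geq1$ put
$$
\mathcal O_j=\big\{U_0\in\mathcal X:\ \|U(t)\|_{L^\infty}>j\varphi(t)\ \text{for some }t\in[0,T^*(U_0))\big\}.
$$
The space $\mathcal X$ embeds continuously in $\A_0$. So $\mathcal O_j$ is open, by Section \ref{cauchy}.

For a suitable $h>0$, the space $\A_h$ embeds continuously and densely in $\mathcal X$. Hence the data $V$ of Theorem \ref{inst} are dense in $\mathcal X$. Take such a $V$.
\begin{itemize}
\item If $T^*(V)<\infty$, its solution is unbounded on $[0,T^*)$, while $\varphi$ is bounded there. So $V\in\mathcal O_j$.
\item If $T^*(V)=\infty$, then $V_n\to V$ in $\mathcal X$. For large $n$ we have $cT_n>j\varphi(T_n)$, so $V_n\in\mathcal O_j$.
\end{itemize}
Thus $\mathcal O_j$ is dense. By Baire's theorem, $\bigcap_j\mathcal O_j$ is a dense $G_\delta$ set, and \eqref{growth} holds on it.
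\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{darboux}]
Let first $N=1$. Let $P$ be the orthogonal projection onto $\C y_1$, and put
$$
\cT=(\lambda-\lambda_1)P+(\lambda-\bar\lambda_1)(I-P)=\lambda I+\cT^{(1)}.
$$
This polynomial is symmetric, because $\sigma_2\overline P\sigma_2=I-P$. It clearly satisfies (b). Define
$$
\tilde L=(\partial\cT+\cT L_U)\cT^{-1},\qquad\tilde M=(\partial_t\cT+\cT M_U)\cT^{-1}.
$$
The residue of $\cT^{-1}$ at $\lambda_1$ is $P$. By \eqref{lin},
$$
(\partial\cT+\cT L_U)(\lambda_1)\,y_1=\partial\big(\cT(\lambda_1)y_1\big)=0 .
$$
So $\tilde L$ has no pole at $\lambda_1$. By symmetry it has none at $\bar\lambda_1$. The same argument applies to $\tilde M$. Thus $\tilde L$ and $\tilde M$ are polynomials in $\lambda$.

Write $Q=Q_U$. Expanding at infinity gives $\tilde L=-i\lambda\sigma_3+\tilde Q$ with $\tilde Q=Q+i[\sigma_3,\cT^{(1)}]$. That is, $\tilde L=L_{\tilde U}$ with
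\begin{equation}\label{onestep}
\tilde U=U+4(\Im\lambda_1)P_{12}.
\end{equation}
Expanding $\tilde M-2\lambda\tilde L$ at infinity gives
$$
\tilde M=2\lambda\tilde L+i\sigma_3(\partial Q-Q^2)-2\partial\cT^{(1)} .
$$
The off-diagonal part of $\cT^{(1)}$ is $\frac1{2i}\sigma_3(\tilde Q-Q)$. The constant term of the identity $\partial\cT=\tilde L\cT-\cT L_U$ is $\partial\cT^{(1)}=\tilde Q\cT^{(1)}-\cT^{(1)}Q$. Hence the diagonal part of $\partial\cT^{(1)}$ is $\frac i2\sigma_3(\tilde Q^2-Q^2)$. Substituting these two expressions gives $\tilde M=M_{\tilde U}$. Equation \eqref{zc} is invariant under changes of variables, so $\tilde U$ solves \eqref{NLS}. This proves (a).

For general $N$, the vectors $\cT(\lambda_j)y_j$ with $j\geq2$ never vanish, and they solve \eqref{lin} for $\tilde U$. We repeat the construction and multiply the $N$ factors. This gives (a) and (b). In the situation of (c), each factor maps $(1,z)^{\mathsf T}$ to a multiple of itself at the given point. So all $N$ projections coincide there and have $P_{12}=\bar z/2$. Now (c) follows from \eqref{onestep}.
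\end{proof}

\end{document}
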